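\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\etal}{\emph{et al.}}

\title{ENTROPY, SAMPLING, AND A LOWER BOUND FOR\\ POINT LOCATION IN SPATIAL SUBDIVISIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Point location in a planar subdivision can be done in logarithmic time with a directed acyclic graph of comparisons that has linear size. It is shown that this is impossible in three dimensions, even for a subdivision with two cells and uniformly distributed queries. More precisely, for every large $n$ there is a simple polyhedron with at most $n$ vertices such that any search graph deciding membership in it in expected time $C\log n$ has more than $n^{1+\gamma}$ nodes, where $\gamma=2^{-2^{O(C)}}$. A search graph of size $n\log^{O(1)}n$ needs expected time $\Omega(\log n\log\log\log n)$. The bounds are unconditional. They allow polynomial tests of any fixed degree, arbitrary sharing of nodes, and searches nested inside other searches. They are obtained by showing that every fast search graph has a much smaller subgraph that still answers some query on a constant fraction of all line segments.
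\end{abstract}

\section{Introduction}

In the point location problem we store a subdivision so that the cell containing a query point can be found quickly. For a planar subdivision of size $n$, space $O(n)$ and query time $O(\log n)$ are achieved by the structures of Kirkpatrick \cite{k83}, Edelsbrunner \etal\ \cite{egs86}, Sarnak and Tarjan \cite{st86}, and Mulmuley \cite{m90}.\footnote{All logarithms are binary.} These four structures have the same form. Each is a directed acyclic graph whose nodes hold comparisons, and a query follows the path dictated by their outcomes. None of them needs the cells to be convex.

Later work adapted the query time to a known query distribution. Iacono \cite{i04} and Arya \etal\ \cite{ammw07} attained the entropy bound for triangulations. Collette, Dujmovi\'c, Iacono, Langerman, and Morin \cite{cdilm09} removed the restriction on the shape of the cells. For every connected planar subdivision and every distribution, they match the expected cost of the best linear decision tree, up to a lower-order term, in $O(n)$ space. Bose \etal\ \cite{bdddkm10} came within a constant factor for disconnected subdivisions. In the plane, therefore, linear space is asymptotically as good as unlimited space.

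Whether $O(n)$ space and $O(\log n)$ query time are possible for three-dimensional subdivisions is Problem~13 of The Open Problems Project \cite{mo01}. For convex subdivisions, Preparata and Tamassia \cite{pt92} obtained $O(\log^2 n)$ time with $O(n\log^2n)$ space, and Goodrich and Tamassia \cite{gt98} reduced the space to $O(n\log n)$. Chan \etal\ \cite{cnrt18} reached $O(n)$ space and $O(\log n)$ time for disjoint axis-parallel boxes. For an arbitrary polyhedral subdivision, point location in the arrangement of its supporting planes gives a linear decision tree of depth $O(\log n)$ and size $O(n^3)$ \cite{c93}.

Little is known about lower bounds. Chazelle's polyhedron \cite{c84} cannot be cut into $o(n^2)$ convex pieces, so a linear decision \emph{tree} for it has quadratic size. This argument fails once nodes may be shared: that polyhedron is a box with two families of parallel notches, and two binary searches decide membership in it. The pointer machine bounds of Chazelle and Liu \cite{cl04} concern queries with many outputs. Erickson's bounds for emptiness queries \cite{e00} hold for partition graphs, which must certify their answers in a prescribed way, and they come from configurations with many incidences. We know of no earlier result that excludes a graph of comparisons with linear size and logarithmic depth for every spatial subdivision.

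This paper excludes such graphs, by a polynomial margin. For every large $n$ we obtain a simple polyhedron $P$ with at most $n$ vertices for which any search graph of size $n2^\sigma$ has expected cost
\begin{equation}\label{eq:main}
   \Omega\Bigl(\log n\cdot\log\log\frac{\log n}{\sigma}\Bigr)
\end{equation}
on a uniformly random point of the unit cube. Here $\sigma$ may be anywhere between $\log\log n$ and a small constant times $\log n$. In particular, \emph{logarithmic query time requires size $n^{1+\Omega(1)}$}. For general subdivisions, this answers Problem~13 negatively in the model of the classical planar solutions. It also shows that, in this model, the theorem of Collette \etal\ has no three-dimensional analogue, even with size $n^{1+o(1)}$ and the loss of any constant factor.

Our model is more generous than the classical structures require. A comparison may test the sign of any polynomial of bounded degree. It may also be decided by a complete search of its own, to any depth of nesting, as when a point is compared with a chain in the method of Lee and Preparata \cite{lp77}. Nothing is assumed about the set of queries that reach a node. The result does have three limitations. It does not cover the unrestricted RAM, or algorithms that keep several pointers or computed real numbers in working memory. It says nothing about convex subdivisions. Finally, we do not claim that (\ref{eq:main}) is tight.

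The proof is a form of cell sampling, a method due to Siegel \cite{s04}, Panigrahy \etal\ \cite{ptw10}, and Larsen \cite{l12}. The polyhedron is a box with thin spikes along random segments. We find a subgraph that is too small to record anything useful about the spikes, but whose rejected queries meet a constant fraction of all possible spikes. Keeping each node independently does not work. A query of cost $C\log n$ would survive with probability $n^{-\Omega(C)}$, and we need about $n^{-1/10}$ however large $C$ is.

Instead we correlate the sampling geometrically. An entropy pigeonhole argument, of the kind used in regularity lemmas \cite{t06}, selects a scale. Tests whose surfaces are far from the query at this scale are nearly predictable, so long runs of them can be sampled together. The other tests nearly vanish at the query. They lie in a vector space of constant dimension, and this lets us replace long runs of them by a single polynomial, which is sampled once.

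Section~\ref{sec:prelim} defines the model and lists the tools we use. Section~\ref{sec:thin} constructs the small subgraph, and Section~\ref{sec:location} derives the lower bounds.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\Gamma=[0,1)^3$ and $b\ge1$ is a fixed integer. All constants, including those in asymptotic notation, depend only on $b$.

\paragraph{Polynomials.}
Let $k=\binom{b+3}{3}\ge4$. We identify a trivariate polynomial of degree at most $b$ with its coefficient vector in $\R^k$, and write $\|f\|$ for its Euclidean norm. On $\Gamma$ we have $|f(q)|\le\sqrt k\|f\|$, and $f$ is $O(\|f\|)$-Lipschitz. For $f\ne0$ and $t>0$,
\begin{equation}\label{eq:remez}
  \vol\{q\in\Gamma:|f(q)|\le t\|f\|\}=O(t^{1/b})\enspace .
\end{equation}
This is the multivariate Remez inequality \cite{bg73,cw01}, combined with the equivalence of norms on $\R^k$.

\paragraph{Search Graphs.}
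A \emph{search graph} $A$ is a finite rooted directed acyclic graph. When a node is \emph{called} on a point $q$, it returns a bit. There are three kinds of nodes.
\begin{enumerate}
\item A \emph{constant} returns a fixed bit.
\item A \emph{test} holds a polynomial $f$ of degree at most $b$, scaled so that $\|f\|=1$. It returns 1 exactly when $f(q)\ge0$.
\item A \emph{branch} has three outgoing edges, to nodes $u$, $v_0$, and $v_1$. It calls $u$ and receives a bit $o$. It then calls $v_o$ and returns the result.
\end{enumerate}
The graph \emph{accepts} $q$ if its root returns 1, and \emph{rejects} $q$ if its root returns 0. Its \emph{size} is its number of nodes. The calls made on $q$ form a binary tree, the \emph{trace} of $q$, and their number is the \emph{cost} of $q$.

An ordinary decision tree or decision DAG is the special case in which $u$ is always a test. A search along a decision DAG that also maintains $\sigma$ bits of memory is simulated by making $2^\sigma$ copies of each node.

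In a \emph{partial} search graph some edges may be missing. An evaluation that needs a missing edge stops, and neither accepts nor rejects. Any set $K$ of nodes that contains the root induces a partial search graph $A[K]$. We write $R(A)$ for the set of points of $\Gamma$ rejected by a possibly partial search graph $A$.

\paragraph{Segments and Shadows.}
A \emph{segment} always means an open segment joining a point of $(0,1)^2\times\{0\}$ to a point of $(0,1)^2\times\{1\}$. The point of a segment $\ell$ at height $z$ is $\ell(z)$. A \emph{random segment} has independent uniform endpoints. The \emph{shadow} of a set $U\subseteq\Gamma$ is the probability that a random segment meets $U$. Two points of a random segment behave almost like independent uniform points:

\begin{lem}\label{lem:pairs}
Let $\ell$ be a random segment, let $z,z'$ be independent and uniform in $(0,1)$, and let $q=\ell(z)$ and $q'=\ell(z')$. For measurable $U\subseteq\Gamma$ and $V\subseteq\Gamma^2$,
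\[
  \Pr(q\in U)\le4\vol(U)
  \qquad\text{and}\qquad
  \Pr((q,q')\in V)\le3\vol(V)^{1/3}\enspace .
\]
\end{lem}

\begin{proof}
Given $z$, each horizontal coordinate of $q$ has the form $(1-z)x+zx'$ with $x,x'$ independent and uniform. Its density is at most $1/\max(z,1-z)\le2$, which gives the first bound.

Given $z\ne z'$, the linear map from the four endpoint coordinates to the four horizontal coordinates of $q$ and $q'$ has determinant $\pm(z-z')^2$. Hence, for every $t>0$,
\[
  \Pr((q,q')\in V)\le\Pr(|z-z'|\le t)+\vol(V)/t^2\le2t+\vol(V)/t^2\enspace .
\]
Let $t$ tend to $\vol(V)^{1/3}$.
\end{proof}

\paragraph{Entropy, Nets, and Sign Patterns.}
We write $H(X\mid Y)$ for conditional Shannon entropy. Further conditioning never increases it.

We use the $\varepsilon$-net theorem \cite{hw87,behw89} in the following form. If a set system on a probability space has VC-dimension at most $d\ge1$, and $m$ is at least a sufficiently large constant times $d$, then with probability at least $1/2$ a sample of $m$ independent points meets every set of probability at least $1/16$.\footnote{Our set system is a finite union of semialgebraic families, so the measurability conditions of the theorem hold.}

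We also use the fact that $M$ polynomials of constant degree in $v$ real variables realize at most $(O(M))^v$ sign patterns in $\{-,0,+\}^M$ \cite{pr93}.

\section{Thinning a Search Graph}\label{sec:thin}

Let $n\ge4$, let $L=\log n$, and suppose that
\begin{equation}\label{eq:range}
   \log L\le\sigma\le L/c_0\enspace .
\end{equation}
Define
\[
  B=\lfloor c_1\log\log(L/\sigma)\rfloor,\qquad
  T=\lfloor BL/1000\rfloor,\qquad
  \alpha=\frac1{6b(k+1)}\le\frac1{30}\enspace .
\]
Here $c_1>0$ is a sufficiently small constant, and $c_0$ is a sufficiently large constant chosen after $c_1$. In particular we may assume that $n$ is large, that $B\ge2000$, and that $L\le T\le L^2$.

In this section $A$ is a search graph with the following properties:
\begin{quote}
$(*)$\quad The size of $A$ is $S\le n2^\sigma$, its expected cost on a uniform point of $\Gamma$ is at most $T/32$, and $\vol(R(A))\ge31/32$.
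\end{quote}
We will find a set $K$ of at most $n/L^2$ nodes such that $R(A[K])$ has shadow at least $1/16$.

\subsection{The Scales $j$ and $J$}

The first lemma provides many widely separated scales.

\begin{lem}\label{lem:scales}
There are integers $L\ge J_0>J_1>\dots>J_B\ge6\sigma/\alpha$ such that every consecutive pair $(J,j)=(J_i,J_{i+1})$ satisfies
\begin{equation}\label{eq:gap}
   16\Lambda^kj\le\alpha J,\qquad\text{where }\Lambda=\frac{32kT}{\alpha J}\enspace .
\end{equation}
\end{lem}

\begin{proof}
Let $a=(32/\alpha)(32k/\alpha)^k$. The double logarithm of $(aB)^{(k+1)^B}$ is $O(B)$, so our choice of constants ensures that
\[
   (aB)^{(k+1)^B}\le\alpha L/(6\sigma)\enspace .
\]
Put $J_0=\lfloor L\rfloor$, $x_i=T/J_i$, and $J_{i+1}=\lfloor 2T/(ax_i^{k+1})\rfloor$. The number being rounded is $\alpha J_i/(16\Lambda^k)$, with $\Lambda$ defined from $J_i$. Thus (\ref{eq:gap}) holds and the sequence decreases.

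We claim that $ax_i\le(aB)^{(k+1)^i}$ for $i\le B$. This is true for $i=0$. If it is true for some $i<B$, then $ax_i^{k+1}\le(ax_i)^{k+1}\le L\le T$. The number being rounded is therefore at least 2, and rounding loses at most half of it. Hence $ax_{i+1}\le a^2x_i^{k+1}\le(ax_i)^{k+1}$, which proves the claim. Finally, $J_B=T/x_B\ge6\sigma/\alpha$.
\end{proof}

For an integer $t\ge0$, partition $\Gamma$ into $8^t$ half-open cubes of side $2^{-t}$, and let $Q_t(q)$ be the cube containing $q$. Given a scale $J$, call a test \emph{coarse} for $q$ if its outcome is constant on $Q_J(q)$, and \emph{fine} otherwise. The polynomial $f$ of a fine test has a zero in $Q_J(q)$, so
\begin{equation}\label{eq:fine}
   |f(q)|=O(2^{-J})\enspace .
\end{equation}
The next lemma says that, at one of our scales, the coarse tests can almost be predicted from the much larger cube $Q_j(q)$.

\begin{lem}\label{lem:entropy}
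There is a consecutive pair $(J,j)$, and there are distributions $\pi(\cdot\mid u,Q)$ on $\{0,1\}$, one for each test $u$ and each cube $Q$ of side $2^{-j}$, with the following property. Let
\[
   Z(q)=\sum\log\frac1{\pi(o\mid u,Q_j(q))}\enspace ,
\]
where the sum is over the calls to coarse tests among the first $T$ calls on $q$, and $u$ and $o$ are the node and outcome of the call. Then $\E[Z(q)]\le L/1000$ for uniform $q\in\Gamma$.
\end{lem}

\begin{proof}
Choose $q\in\Gamma$ and $I\in\{1,\dots,T\}$ uniformly and independently. If the $I$th call on $q$ exists and is to a test, let $U$ be that test and let $O$ be its outcome. Otherwise let $U=\bot$ and $O=0$.

The function $h(t)=H(O\mid U,Q_t)$ is nonincreasing and takes values in $[0,1]$. Hence some consecutive pair has $h(j)-h(J)\le1/B$. Fix this pair. Let $F=1$ if $U$ is a test that is coarse for $q$, and let $F=0$ otherwise. Then $F$ is determined by $(U,Q_J)$, and so is $O$ when $F=1$. Since $Q_J$ determines $Q_j$,
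\[
  h(J)=\Pr(F=0)\,H(O\mid U,Q_J,F=0)\le\Pr(F=0)\,H(O\mid U,Q_j,F=0)\enspace .
\]
Consequently,
\[
  h(j)\ge H(O\mid U,Q_j,F)\ge\Pr(F=1)\,H(O\mid U,Q_j,F=1)+h(J)\enspace .
\]
Define $\pi(o\mid u,Q)=\Pr(O=o\mid U=u,\,Q_j=Q,\,F=1)$, or $1/2$ if the condition has probability zero. Then
\[
  \E[Z]=T\Pr(F=1)\,H(O\mid U,Q_j,F=1)\le T/B\le L/1000\enspace .\qedhere
\]
\end{proof}

From now on we fix this pair $(J,j)$ and the corresponding $\Lambda\ge3$, and we put $\theta=2^{-J/(k+1)}$. Since $J>j\ge6\sigma/\alpha$ and $\sigma\ge\log L$, we have
\begin{equation}\label{eq:room}
  j\ge\sigma+5\log L,\qquad j\ge2+\log(2T),\qquad
  \theta\le2^{-\alpha J}\le L^{-6}\enspace .
\end{equation}

A point $q\in\Gamma$ is \emph{good} if it is rejected, its cost is at most $T$, and $Z(q)\le L/30$. By $(*)$ and Markov's inequality, the points that are not good have volume at most $1/32+1/32+3/100<1/8$.

\subsection{Pieces and Their Ranks}

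A binary tree with $t$ vertices can be partitioned, for any real $w\ge1$, into at most $1+t/w$ connected pieces with at most $3w$ vertices each. To do so, repeatedly detach a smallest rooted subtree that has at least $w$ vertices, and let the remainder be the last piece. Each detached subtree has fewer than $2w+1$ vertices.

Let $w_i=T/\Lambda^i$. By (\ref{eq:gap}) we have $\Lambda^k\le J\le T$, so $w_k\ge1$. For a good point $q$, the whole trace is the only \emph{piece of level} 0. For $i=1,\dots,k$, the pieces of level $i$ are obtained by partitioning every piece of level $i-1$ with $w=w_i$, using a fixed rule for ties. A piece of level $i$ has at most $3w_i$ calls. The number of pieces of level $i$ is at most $T$, and also at most
\begin{equation}\label{eq:count}
   1+\Lambda+\dots+\Lambda^i\le2\Lambda^i\enspace .
\end{equation}

We also need to count possible pieces without reference to a query. A \emph{fragment} is a rooted tree of calls, specified by the node of $A$ at its top and by the following record for each call. For a branch, we record whether its first call is included, and whether its second call is omitted, goes to $v_0$, or goes to $v_1$. For a test, we record one of the marks ``fine'' and ``coarse''. Every piece is a fragment. Each record has at most six possible values, and the records in preorder determine the tree. Thus the number of fragments with at most $3w_i$ calls is at most
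\begin{equation}\label{eq:fragments}
   S\cdot6^{3w_i}\le S\cdot2^{8w_i}\enspace .
\end{equation}

For a fragment $X$, let $M_X$ be the matrix with one row for each fine call, namely the polynomial of its test. Let $s_1\ge\dots\ge s_k\ge0$ be the singular values of $M_X$, padded with zeros. The \emph{rank} of $X$ is 0 if $X$ has no fine call. Otherwise it is the largest $r$ with $s_r\ge\theta^{r-1}$, which exists because $s_1\ge1$. Adding rows does not decrease singular values, so a piece has rank at most that of any piece containing it.

If $X$ has rank $r\ge1$, let $\Pi_X$ be the orthogonal projection of $\R^k$ onto the span of the first $r$ right singular vectors of $M_X$. By the definition of rank,
\begin{align}
 &\text{every $f$ in the range of $\Pi_X$ equals $M_X^{\mathsf T}y$ for some $y$ with $\|y\|\le\theta^{1-r}\|f\|$,}\label{eq:lift}\\
 &\|M_X(I-\Pi_X)\|\le\theta^r\enspace ,\label{eq:tail}
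\end{align}
where matrix norms are operator norms.

Since $\sum_e\|\Pi_Xe\|^2=r$, where $e$ ranges over the standard basis, some $e$ has $\|\Pi_Xe\|\ge1/\sqrt k$. Take the first such $e$, and round each coordinate of $\Pi_Xe$ to the nearest multiple of $\theta$. We call the resulting polynomial $g(X)\in\theta\Z^k$ the \emph{signature} of $X$.

A fragment $Y$ is \emph{compatible} with $g\in\theta\Z^k$ if $Y$ has positive rank and $\|g-\Pi_Ye\|\le k\theta$ for some standard basis vector $e$. Each fragment is compatible with only $O(1)$ polynomials.

The following lemma says that a signature confines the query to a thin set, and that a small piece of equal rank almost determines it.

\begin{lem}\label{lem:signature}
Let $X$ be a piece of positive rank in the trace of a good point $q$, and let $g=g(X)$.
\begin{enumerate}
\item[(a)] $\|g\|\ge1/(2\sqrt k)$ and $|g(q)|=O(\theta)$.
\item[(b)] Every piece $Y\subseteq X$ with the same rank as $X$ is compatible with $g$.
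\end{enumerate}
\end{lem}

\begin{proof}
Let $r$ be the rank of $X$, and let $f=\Pi_Xe$ be the vector rounded to obtain $g$. Then $1/\sqrt k\le\|f\|\le1$ and $\|g-f\|\le\sqrt k\,\theta/2$. As $\theta\le1/k$, the bound on $\|g\|$ follows.

The matrix $M_X$ has at most $T$ rows. By (\ref{eq:fine}), each row is a polynomial whose value at $q$ is $O(\theta^{k+1})$. By (\ref{eq:lift}), the Cauchy--Schwarz inequality, and (\ref{eq:room}),
\[
  |f(q)|\le\theta^{1-r}\sqrt T\cdot O(\theta^{k+1})=O(\sqrt T\,\theta^2)=O(\theta)\enspace .
\]
Rounding changes the value at $q$ by $O(\theta)$. This proves (a).

For (b), let $u$ be a unit vector in the range of $\Pi_Y$, and write $u=M_Y^{\mathsf T}y$ with $\|y\|\le\theta^{1-r}$. The matrix $M_Y$ is obtained from $M_X$ by deleting rows, so (\ref{eq:tail}) gives
\[
  \|(I-\Pi_X)u\|\le\|M_Y(I-\Pi_X)\|\,\|y\|\le\theta^r\theta^{1-r}=\theta\enspace .
\]
The ranges of $\Pi_X$ and $\Pi_Y$ have the same dimension. Hence $\|\Pi_X-\Pi_Y\|=\|(I-\Pi_X)\Pi_Y\|$, both being the sine of the largest principal angle between these ranges. It follows that $\|g-\Pi_Ye\|\le\sqrt k\,\theta/2+\theta\le k\theta$.
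\end{proof}

\subsection{The Random Set $K$}

We now assign \emph{keys} to the good points. Each key is selected independently, with its own probability, and each selected key contributes some nodes to $K$. There are two kinds of keys.

\paragraph{Signature Keys.}
For $1\le i\le k$, a good point owns the key $(i,g(X))$ for every piece $X$ of level $i-1$ and positive rank in its trace. The key $(i,g)$ is selected with probability $2^{-8w_i-j}$. It contributes the nodes of all fragments that have at most $3w_i$ calls and are compatible with $g$.

\paragraph{Transcript Keys.}
Let $Y$ be a piece of level $k$ and rank 0 in the trace of a good point $q$. A \emph{hole} of $Y$ is a call outside $Y$ whose parent is in $Y$. The \emph{transcript} of $Y$ consists of the cube $Q_j(q)$, the tree $Y$ with its holes, and the bit returned by each hole and by each test in $Y$. The point $q$ owns this transcript as a key. If selected, the key contributes the nodes of $Y$.

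The selection probability is defined by the following experiment. Choose a node of $A$ and a cube $Q$ of side $2^{-j}$, both uniformly, and simulate a call to the node. Every call after the first is independently declared a hole with probability $1/T$. A hole returns a uniform random bit and makes no further calls. A test $u$ that is not a hole returns a bit drawn from $\pi(\cdot\mid u,Q)$. Other calls behave as usual. Let $\mu(\tau)$ be the probability that the experiment produces the transcript $\tau$. Then $\sum_\tau\mu(\tau)\le1$ and $\mu(\tau)\le1/S$.

A transcript is \emph{heavy} if the good points that own it have volume at least $n^{-1/2}$, and \emph{light} otherwise. Heavy transcripts are always selected. A light transcript $\tau$ is selected with probability $S2^{-j}\mu(\tau)$.

\medskip
A good point \emph{survives} if all of its keys are selected. There are finitely many keys, and the owners of each form a semialgebraic set. We first check that $K$ is small and answers the surviving queries.

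\begin{lem}\label{lem:size}
Every surviving point is rejected by $A[K]$, and $\E|K|=O(n/L^3)$.
\end{lem}

\begin{proof}
Consider a call in the trace of a surviving point, and let $X_0\supseteq\dots\supseteq X_k$ be the pieces that contain it. If $X_k$ has rank 0, then its transcript puts the node of the call into $K$. Otherwise the ranks of these pieces form a nonincreasing sequence of $k+1$ numbers in $\{1,\dots,k\}$. So $X_{i-1}$ and $X_i$ have the same rank for some $i$. By Lemma~\ref{lem:signature}(b), the key $(i,g(X_{i-1}))$ puts all nodes of $X_i$ into $K$. Thus the whole trace stays in $K$, and $A[K]$ rejects the point just as $A$ does.

A fragment with at most $3w_i\le T$ calls is compatible with $O(1)$ polynomials. By (\ref{eq:fragments}), the expected number of nodes contributed by signature keys is at most
\[
  \sum_{i=1}^kS2^{8w_i}\cdot O(1)\cdot2^{-8w_i-j}\cdot T=O(ST2^{-j})\enspace .
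\]
Light transcripts contribute at most $\sum_\tau S2^{-j}\mu(\tau)T\le ST2^{-j}$ nodes in expectation. A point owns at most $T$ transcripts, so there are at most $T\sqrt n$ heavy ones, and they contribute at most $T^2\sqrt n$ nodes. By (\ref{eq:room}) and $T\le L^2$, the total is $O(n/L^3)$.
\end{proof}

The \emph{price} of a key that is selected with probability $p$ is $\log(1/p)$. The next lemma is the purpose of the construction: the total price is a small fraction of $L$, although the trace may have many more than $L$ calls.

\begin{lem}\label{lem:price}
The signature keys of a good point have total price at most $\alpha J$. All of its keys together have total price at most $L/10$.
\end{lem}

\begin{proof}
By (\ref{eq:count}) and (\ref{eq:gap}), the signature keys have total price at most
\[
  \sum_{i=1}^k2\Lambda^{i-1}(8w_i+j)\le\frac{16kT}{\Lambda}+2\Lambda^kj
  \le\frac{\alpha J}2+\frac{\alpha J}8\le\alpha J\enspace .
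\]
Now let $Y$ be a piece of level $k$ and rank 0 with $h_Y$ holes. All its tests are coarse. Let $Z_Y$ be their contribution to $Z(q)$. Since $(1-1/T)^T\ge1/4$, the transcript $\tau$ of $Y$ satisfies
\[
  \mu(\tau)\ge S^{-1}\cdot8^{-j}\cdot\tfrac14\cdot(2T)^{-h_Y}\cdot2^{-Z_Y}\enspace .
\]
Its price is therefore at most $4j+2+h_Y\log(2T)+Z_Y$.

Every hole is the top call of a piece of level $k$, and is a hole of only one piece. So there are at most $2\Lambda^k$ holes in all. By (\ref{eq:room}) and (\ref{eq:gap}), the transcripts have total price at most
\[
  2\Lambda^k\bigl(4j+2+\log(2T)\bigr)+Z(q)\le10\Lambda^kj+L/30\le\alpha J+L/30\enspace .
\]
Since $\alpha J\le L/30$, the two kinds of keys together have price at most $L/10$.
\end{proof}

\subsection{The Shadow of the Surviving Points}

A set of volume $n^{-1/10}$ can have a tiny shadow. The surviving points do not, because two points of a random segment rarely share a key whose selection is in doubt.

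\begin{thm}\label{thm:thin}
If $\sigma$ satisfies (\ref{eq:range}) and $A$ satisfies $(*)$, then there is a set $K$ of at most $n/L^2$ nodes of $A$ such that $R(A[K])$ has shadow at least $1/16$.
\end{thm}

\begin{proof}
Let $p(q)$ be the probability that a good point $q$ survives. Put $\xi(q)=1/p(q)$ if $q$ is good and survives, and $\xi(q)=0$ otherwise. Choose a random segment $\ell$ independently of the keys, and let
\[
   W=\int_0^1\xi(\ell(z))\,dz\enspace .
\]
Let $q,q'$ be as in Lemma~\ref{lem:pairs}. That lemma gives $\E[W]=\Pr(q\text{ is good})\ge1-4/8=1/2$.

We have $\E[W^2]=\E[\xi(q)\xi(q')]$. For two fixed good points, the expectation of $\xi(q)\xi(q')$ is $2^x$, where $x$ is the total price of their common keys. Let $V_1$ be the set of pairs of good points with a common signature key, and let $V_2$ be the set of pairs with a common light transcript. Heavy transcripts have price 0, so Lemma~\ref{lem:price} gives
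\[
  \E[W^2]\le1+2^{\alpha J}\Pr((q,q')\in V_1)+n^{1/10}\Pr((q,q')\in V_2)\enspace .
\]
By Lemma~\ref{lem:signature}(a) and (\ref{eq:remez}), the owners of any one signature key have volume $O(\theta^{1/b})=O(2^{-6\alpha J})$. A point owns at most $kT$ signature keys, so $\vol(V_1)=O(T2^{-6\alpha J})$. In the same way, $\vol(V_2)\le Tn^{-1/2}$. By Lemma~\ref{lem:pairs} and (\ref{eq:room}),
\[
  \E[W^2]\le1+O(T^{1/3}2^{-\alpha J})+3T^{1/3}n^{1/10-1/6}\le2\enspace .
\]
Hence $\Pr(W>0)\ge\E[W]^2/\E[W^2]\ge1/8$. If $W>0$ then $\ell$ contains a surviving point. So the set of surviving points has expected shadow at least $1/8$.

By Lemma~\ref{lem:size} and Markov's inequality, $\Pr(|K|>n/L^2)=O(1/L)\le1/16$. A shadow is at most 1, so some selection of keys has $|K|\le n/L^2$ and shadow at least $1/16$. Lemma~\ref{lem:size} shows that its surviving points belong to $R(A[K])$.
\end{proof}

\section{Point Location in Spatial Subdivisions}\label{sec:location}

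We now choose the input. The following lemma gives one set of segments that no small partial search graph can avoid, unless it rejects a set of small shadow.

\begin{lem}\label{lem:net}
For all sufficiently large $n$, there is a set $\mathcal N$ of $\lfloor n/5\rfloor$ segments, with pairwise disjoint closures, that has the following property. If $A'$ is a partial search graph with at most $n/\log^2n$ nodes and $R(A')$ has shadow at least $1/16$, then some segment of $\mathcal N$ meets $R(A')$.
\end{lem}

\begin{proof}
Let $s=\lfloor n/\log^2n\rfloor$. Associate with each partial search graph $A'$ of size at most $s$ the set of segments that meet $R(A')$. We bound the VC-dimension of this set system. Such a graph is specified by one of $s^{O(s)}$ combinatorial structures and by $s$ polynomials $f_1,\dots,f_s$, some of which may be unused. The polynomials have $ks$ coefficients in all.

Fix a segment $\ell$ and two polynomials $f_u,f_v$. The roots on $\ell$ of those among the two that do not vanish identically on $\ell$ cut it into at most $4b+1$ points and open intervals. Define the \emph{type} of $(\ell,u,v)$ to be the sequence of sign pairs of $f_u,f_v$ on these parts, from bottom to top. There are $O(1)$ types, and each is described by a first-order formula of constant size over the reals. By quantifier elimination, the type is determined by the signs of $O(1)$ polynomials of constant degree in the coefficients of $f_u$ and $f_v$.

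The types of all pairs determine the order of all roots along $\ell$, including ties. They also determine the sign of each $f_u$ at and between these roots. Hence they determine the set of sign vectors that $(f_1,\dots,f_s)$ takes on $\ell$. Together with the combinatorial structure, this determines whether $\ell$ meets $R(A')$.

For $t$ fixed segments, all types are thus determined by the signs of $O(ts^2)$ polynomials of constant degree in $ks$ variables. So our set system induces at most $s^{O(s)}(O(ts^2))^{ks}$ subsets of these segments. If it induces all $2^t$ subsets, then $t=O(s\log s)=O(n/\log n)$.

By the $\varepsilon$-net theorem, $\lfloor n/5\rfloor$ independent random segments have the required property with probability at least $1/2$. Because we are in $\R^3$, their closures are pairwise disjoint with probability 1.
\end{proof}

Combining this lemma with Theorem~\ref{thm:thin} gives a lower bound even for search graphs that only separate the segments from most of the cube.

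\begin{lem}\label{lem:filter}
Let $\sigma$ satisfy (\ref{eq:range}). Let $A$ be a search graph of size at most $n2^\sigma$ that accepts every point of every segment of $\mathcal N$ and has $\vol(R(A))\ge31/32$. Then the expected cost of $A$ on a uniform point of $\Gamma$ is $\Omega(L\log\log(L/\sigma))$, where $L=\log n$.
\end{lem}

\begin{proof}
Suppose that the expected cost is at most $T/32$. Then $A$ satisfies $(*)$. By Theorem~\ref{thm:thin} and Lemma~\ref{lem:net}, some subgraph $A[K]$ rejects a point on a segment of $\mathcal N$. Then $A$ rejects this point too, a contradiction. So the expected cost exceeds $T/32=\Omega(L\log\log(L/\sigma))$.
\end{proof}

Two other classical problems inherit this bound. Search graphs in other dimensions are defined exactly as in $\R^3$.

\begin{cor}
For $\sigma$ satisfying (\ref{eq:range}), search graphs of size at most $n2^\sigma$ need worst-case cost (\ref{eq:main}) to decide whether a point of $\R^2$ lies on one of $n$ given lines, or whether a point of $\R^5$ violates one of $n$ given linear inequalities.
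\end{cor}

\begin{proof}
Construct $\mathcal N$ for degree $2b$ and project its segments to the $xz$-plane. The projections lie on lines $x=a_i+d_iz$. A search graph for the first problem on these lines, viewed as a graph in $\R^3$ that ignores $y$, satisfies the hypotheses of Lemma~\ref{lem:filter}.

For the second problem, use the inequalities $(x-a_i-d_iz)^2\ge\varepsilon$, which are linear in $(x,z,x^2,xz,z^2)$. Substituting these five monomials turns a search graph in $\R^5$ into one of degree at most $2b$ in $\R^3$; tests that become identically zero are replaced by constants. This graph accepts the segments. For small $\varepsilon>0$ it rejects at least $31/32$ of $\Gamma$, so Lemma~\ref{lem:filter} applies again.
\end{proof}

It remains to turn $\mathcal N$ into a subdivision. A polyhedron is \emph{simple} if it is homeomorphic to a closed ball. A search graph \emph{locates points in} a polyhedron $P$ if it accepts the interior of $P$ and rejects the exterior. It may give either answer on the boundary.

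\begin{thm}\label{thm:main}
Fix a degree bound $b$. For all sufficiently large $n$ there is a simple polyhedron $P\subset\R^3$ with at most $n$ vertices that has the following properties. Let $A$ be a search graph that locates points in $P$, and consider its expected cost on a uniform point of the unit cube.
\begin{enumerate}
\item If $A$ has size at most $n2^\sigma$, where $\log\log n\le\sigma\le(\log n)/c_0$, then its expected cost is
\[
   \Omega\Bigl(\log n\cdot\log\log\frac{\log n}{\sigma}\Bigr)\enspace .
\]
In particular, size $n\log^{O(1)}n$ forces expected cost $\Omega(\log n\log\log\log n)$.
\item For every $C\ge1$ there is a $\gamma=2^{-2^{O(C)}}>0$ such that, if the expected cost of $A$ is at most $C\log n$ and $n$ is large enough in terms of $C$, then $A$ has more than $n^{1+\gamma}$ nodes.
\end{enumerate}
On the other hand, a linear decision tree of depth $O(\log n)$ locates points in $P$. Thus no family of search graphs of size $n^{1+o(1)}$ comes within a constant factor of the best linear decision tree.
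\end{thm}

\begin{proof}
Start with the box $[-1,2]^2\times[-1,0]$. For each segment of $\mathcal N$, attach a tetrahedron whose apex is the upper endpoint of the segment and whose base is a small triangle, on the top face of the box, centred at the lower endpoint. The closed segments are pairwise disjoint. So, if the triangles are small enough, the tetrahedra are pairwise disjoint and have total volume at most $1/32$.

The union $P$ of the box and the tetrahedra is a simple polyhedron with $4\lfloor n/5\rfloor+8\le n$ vertices. Its interior contains every segment of $\mathcal N$, and its exterior contains at least $31/32$ of $\Gamma$. Lemma~\ref{lem:filter} now gives the first statement. Its special case follows by taking $\sigma=\Theta(\log\log n)$.

For the second statement, let $\gamma=2^{-2^{c_2C}}$ and $\sigma=\gamma\log n$, where $c_2$ is a sufficiently large constant. Then (\ref{eq:range}) holds for large $n$, and $\log\log((\log n)/\sigma)=c_2C$. By the first statement, every search graph of size at most $n^{1+\gamma}$ that locates points in $P$ has expected cost greater than $C\log n$.

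Finally, $P$ has $O(n)$ faces, and point location in the arrangement of their supporting planes \cite{c93} provides the linear decision tree.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ammw07} S.~Arya, T.~Malamatos, D.~M. Mount, and K.~C. Wong. Optimal expected-case planar point location. \emph{SIAM J. Comput.} 37, 2007.

\bibitem{behw89} A.~Blumer, A.~Ehrenfeucht, D.~Haussler, and M.~K. Warmuth. Learnability and the Vapnik--Chervonenkis dimension. \emph{J. ACM} 36, 1989.

\bibitem{bdddkm10} P.~Bose, L.~Devroye, K.~Dou\"ieb, V.~Dujmovi\'c, J.~King, and P.~Morin. Point location in disconnected planar subdivisions. arXiv:1001.2763, 2010.

\bibitem{bg73} Yu.~A. Brudnyi and M.~I. Ganzburg. On an extremal problem for polynomials in $n$ variables. \emph{Math. USSR Izvestiya} 7, 1973.

\bibitem{cw01} A.~Carbery and J.~Wright. Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\R^n$. \emph{Math. Res. Lett.} 8, 2001.

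\bibitem{cnrt18} T.~M. Chan, Y.~Nekrich, S.~Rahul, and K.~Tsakalidis. Orthogonal point location and rectangle stabbing queries in 3-d. \emph{Proc. ICALP}, 2018. arXiv:1805.08602.

\bibitem{c84} B.~Chazelle. Convex partitions of polyhedra: a lower bound and worst-case optimal algorithm. \emph{SIAM J. Comput.} 13, 1984.

\bibitem{c93} B.~Chazelle. Cutting hyperplanes for divide-and-conquer. \emph{Discrete Comput. Geom.} 9, 1993.

\bibitem{cl04} B.~Chazelle and D.~Liu. Lower bounds for intersection searching and fractional cascading in higher dimension. \emph{J. Comput. Syst. Sci.} 68, 2004.

\bibitem{cdilm09} S.~Collette, V.~Dujmovi\'c, J.~Iacono, S.~Langerman, and P.~Morin. Entropy, triangulation, and point location in planar subdivisions. arXiv:0901.1908, 2009.

\bibitem{egs86} H.~Edelsbrunner, L.~J. Guibas, and J.~Stolfi. Optimal point location in a monotone subdivision. \emph{SIAM J. Comput.} 15, 1986.

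\bibitem{e00} J.~Erickson. Space-time tradeoffs for emptiness queries. \emph{SIAM J. Comput.} 29, 2000.

\bibitem{gt98} M.~T. Goodrich and R.~Tamassia. Dynamic trees and dynamic point location. \emph{SIAM J. Comput.} 28, 1998.

\bibitem{hw87} D.~Haussler and E.~Welzl. $\varepsilon$-nets and simplex range queries. \emph{Discrete Comput. Geom.} 2, 1987.

\bibitem{i04} J.~Iacono. Expected asymptotically optimal planar point location. \emph{Comput. Geom.} 29, 2004.

\bibitem{k83} D.~Kirkpatrick. Optimal search in planar subdivisions. \emph{SIAM J. Comput.} 12, 1983.

\bibitem{l12} K.~G. Larsen. Higher cell probe lower bounds for evaluating polynomials. \emph{Proc. FOCS}, 2012.

\bibitem{lp77} D.~T. Lee and F.~P. Preparata. Location of a point in a planar subdivision and its applications. \emph{SIAM J. Comput.} 6, 1977.

\bibitem{mo01} J.~S.~B. Mitchell and J.~O'Rourke. Computational geometry column 42. \emph{Internat. J. Comput. Geom. Appl.} 11, 2001. Continued, with E.~D. Demaine, as The Open Problems Project.

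\bibitem{m90} K.~Mulmuley. A fast planar partition algorithm, I. \emph{J. Symbolic Comput.} 10, 1990.

\bibitem{ptw10} R.~Panigrahy, K.~Talwar, and U.~Wieder. Lower bounds on near neighbor search via metric expansion. \emph{Proc. FOCS}, 2010.

\bibitem{pr93} R.~Pollack and M.-F. Roy. On the number of cells defined by a set of polynomials. \emph{C. R. Acad. Sci. Paris} 316, 1993.

\bibitem{pt92} F.~P. Preparata and R.~Tamassia. Efficient point location in a convex spatial cell-complex. \emph{SIAM J. Comput.} 21, 1992.

\bibitem{st86} N.~Sarnak and R.~E. Tarjan. Planar point location using persistent search trees. \emph{Comm. ACM} 29, 1986.

\bibitem{s04} A.~Siegel. On universal classes of extremely random constant-time hash functions. \emph{SIAM J. Comput.} 33, 2004.

\bibitem{t06} T.~Tao. Szemer\'edi's regularity lemma revisited. \emph{Contrib. Discrete Math.} 1, 2006.

\end{thebibliography}
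\end{document}
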